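\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{OldTheorem}{Theorem}
\renewcommand{\theOldTheorem}{\Alph{OldTheorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Sharp Weyl multipliers]{Sharp Weyl multipliers for the rearranged trigonometric and Walsh systems}
\author{Claude}
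\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C05, 42C10, 42C20, 42A20}
\keywords{Trigonometric series, Walsh series, Weyl multipliers, Menshov--Rademacher theorem}

\begin{document}

\begin{abstract}
We prove that a nondecreasing sequence $w(n)$ is a Weyl multiplier for all rearrangements of the trigonometric system if and only if $\liminf w(n)/\log^2n>0$, and that it is a Weyl multiplier for unconditional convergence almost everywhere if and only if
\[
\sum_{n=2}^\infty\frac{\log n}{n\,w(n)}<\infty .
\]
The same holds for the Walsh system. This solves two problems posed by Ul'yanov in 1964. Both criteria follow from the existence of a rearranged polynomial of degree $N$ and unit $L^2$ norm whose partial sums reach $c\log N$ on a set of measure $1/2$. The order $\log N$ is best possible; the order known before was $\sqrt{\log N}$.
\end{abstract}

\maketitle

\section{Introduction}

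Let $\Phi=\{\phi_n\}_{n\ge1}$ be an orthonormal system in $L^2(0,1)$, and let $w(n)$ be a nondecreasing sequence of positive numbers. One calls $w$ a \emph{Weyl multiplier} for $\Phi$ if the series
\begin{equation}\label{series}
\sum_{n=1}^\infty a_n\phi_n(x)
\end{equation}
converges almost everywhere whenever
\begin{equation}\label{weight}
\sum_{n=1}^\infty|a_n|^2w(n)<\infty .
\end{equation}
Rearrangements can be brought into this notion in two ways.

\begin{definition}
The sequence $w$ is an \emph{RC-multiplier} for $\Phi$ if it is a Weyl multiplier for $\{\phi_{\sigma(n)}\}$ for every permutation $\sigma$ of the positive integers.
\end{definition}

\begin{definition}
The sequence $w$ is a \emph{UC-multiplier} for $\Phi$ if \eqref{weight} implies that each rearrangement of the series \eqref{series} converges almost everywhere.
\end{definition}

For the class of all orthonormal systems both kinds of multipliers are understood (see \cite{KS}). We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$, and $a\sim b$ if $a\lesssim b\lesssim a$.

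\begin{OldTheorem}[Menshov \cite{Men}, Rademacher \cite{Rad}]\label{MR}
For every orthonormal system and every $N\ge2$,
\[
\Big\|\max_{m\le N}\Big|\sum_{n=1}^ma_n\phi_n\Big|\Big\|_2\lesssim\log N\Big(\sum_{n=1}^N|a_n|^2\Big)^{1/2},
\]
and $\log^2(n+1)$ is a Weyl multiplier. No sequence $o(\log^2n)$ is a Weyl multiplier for all orthonormal systems.
\end{OldTheorem}

\begin{OldTheorem}[Orlicz \cite{Orl}, Tandori \cite{Tan}]\label{OT}
Let $\lambda(n)$ be positive and increasing. Then $\lambda(n)\log^2(n+1)$ is a UC-multiplier for all orthonormal systems if and only if $\sum_{n\ge2}1/(n\lambda(n)\log n)<\infty$.
\end{OldTheorem}

The systems that show the sharpness of these theorems are built for that purpose. In 1964 Ul'yanov \cite{Uly} asked what happens for the two classical systems of characters:

1) What is the optimal RC-multiplier for the trigonometric (Walsh) system?

2) Which sequences are UC-multipliers for the trigonometric (Walsh) system?

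The history of these problems is told in \cite{Kar20,Kar26}. The best necessary conditions obtained so far are the following.

\begin{OldTheorem}[Bochkarev \cite{Boc} and Nakata \cite{Nak} for the Walsh system, Karagulyan \cite{Kar20} for the trigonometric system]\label{old}
No sequence $w(n)=o(\log n)$ is an RC-multiplier, and every UC-multiplier satisfies $\sum_n1/(nw(n))<\infty$.
\end{OldTheorem}

From now on $\Phi$ is either the trigonometric system $\phi_n(x)=e^{2\pi inx}$ on $\T=\mathbb R/\Z$ or the Walsh system in Paley's numbering. Let $\Sigma_N$ be the set of permutations of $\{1,\dots,N\}$. For $\sigma\in\Sigma_N$ put
\[
T_{\sigma,N}f(x)=\max_{1\le m\le N}\Big|\sum_{k=1}^mc_{\sigma(k)}\phi_{\sigma(k)}(x)\Big|,\qquad c_k=\int_0^1f\,\overline{\phi_k}.
\]

\begin{OldTheorem}[Karagulyan \cite{Kar20} for the trigonometric system, Lewko \cite{Lew} for the Walsh system]\label{KL}
For every $N\ge2$ there is $\sigma\in\Sigma_N$ with $\|T_{\sigma,N}\|_{L^2\to L^2}\sim\log N$.
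\end{OldTheorem}

Almost everywhere convergence, however, depends on the size of $T_{\sigma,N}f$ on sets of fixed measure, and on such sets both \cite{Kar20} and \cite{Lew} reach only $\sqrt{\log N}$. This is why Theorem \ref{old} is a factor $\log n$ away from Theorems \ref{MR} and \ref{OT}; the gap is recorded as open in \cite{Kar26}. Our main result closes it.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that for every $N\ge2$ one can find $\sigma\in\Sigma_N$ and a polynomial $P=\sum_{n=1}^Na_n\phi_n$ with $\|P\|_2=1$ and
\begin{equation}\label{maineq}
\big|\{x:\ T_{\sigma,N}P(x)\ge c\log N\}\big|\ge\frac12 .
\end{equation}
For the Walsh system the coefficients can be taken real.
\end{theorem}

This contains Theorem \ref{KL}. Together with Theorem \ref{MR} it gives at once the exact order of the weak norm $\|T\|_{L^2\to L^{2,\infty}}=\sup_{\|f\|_2\le1,\,\lambda>0}\lambda|\{|Tf|>\lambda\}|^{1/2}$.

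\begin{corollary}\label{Cweak}
For every $N\ge2$ we have
\[
\max_{\sigma\in\Sigma_N}\|T_{\sigma,N}\|_{L^2\to L^{2,\infty}}\sim\max_{\sigma\in\Sigma_N}\|T_{\sigma,N}\|_{L^2\to L^1}\sim\log N .
\]
\end{corollary}

In \cite{Kar20} it was asked whether the first of these maxima is $O(\sqrt{\log N})$, so the answer is negative. The next two corollaries solve Ul'yanov's problems for both systems.

\begin{corollary}\label{CRC}
A nondecreasing sequence $w(n)>0$ is an RC-multiplier for $\Phi$ if and only if
\begin{equation}\label{RC}
\liminf_{n\to\infty}\frac{w(n)}{\log^2n}>0 .
\end{equation}
If \eqref{RC} fails, then for some permutation $\sigma$ and some coefficients satisfying \eqref{weight} the series $\sum a_n\phi_{\sigma(n)}$ diverges almost everywhere.
\end{corollary}

\begin{corollary}\label{CUC}
A nondecreasing sequence $w(n)>0$ is a UC-multiplier for $\Phi$ if and only if
\begin{equation}\label{UC}
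\sum_{n=2}^\infty\frac{\log n}{n\,w(n)}<\infty .
\end{equation}
If \eqref{UC} fails, then some series \eqref{series} satisfying \eqref{weight} has a rearrangement that diverges almost everywhere.
\end{corollary}

Thus the trigonometric and Walsh systems have no RC- or UC-multipliers other than those common to all orthonormal systems.

Kashin asked whether the left side of \eqref{kash} below is $o(\sqrt n\log n)$ uniformly over all orthonormal systems (see the introduction of \cite{Kar20}). By duality we obtain a negative answer.

\begin{corollary}\label{CK}
For every $n\ge2$ there are orthonormal functions $\psi_1,\dots,\psi_n$ on $(0,1)$ with values $\pm1$ such that
\begin{equation}\label{kash}
\Big(\int_0^1\!\!\int_0^1\max_{1\le m\le n}\Big|\sum_{k=1}^m\psi_k(x)\psi_k(y)\Big|^2dx\,dy\Big)^{1/2}\gtrsim\sqrt n\,\log n .
\end{equation}
\end{corollary}

\begin{remark}
In the examples behind Theorem \ref{KL} the $L^2$ norm of the maximal function is shared equally by about $\log N$ sets, on which this function has exponentially different heights. We multiply all the polynomials of such an example by one function of additional variables. This keeps their spectra disjoint and their norms unchanged, but it brings the heights to a common level. The multiplier comes from a system of linear equations over $\F_2$ (Section \ref{S3}), and the main difficulty is to find a suitable system with only $O(\log N)$ unknowns (Section \ref{S4}). The resulting constant $c$ is very small, and we make no attempt to optimize it.
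\end{remark}

\begin{remark}
Lemmas \ref{ridge} and \ref{four} are due to Lewko \cite[Section 4.1]{Lew}; we include their proofs. Lewko's example is a discrete counterpart of Demeter's example \cite{Dem}, on which \cite{Kar20} is based. The matrix identity in Lemma \ref{cliff} is a characteristic two case of the linearization of forms by generalized Clifford algebras \cite{Chi,BH}. In complexity theory, functions are encoded by ranks of matrices with affine entries in \cite{IK}, and savings from computing many copies of a function at once appear in \cite{Pot}. Lemma \ref{spread} and the passage from Theorem \ref{main} to Corollaries \ref{CRC} and \ref{CUC} follow the corresponding arguments of \cite{Kar20}, which in turn use classical devices.
\end{remark}

\section{Ridge polynomials and Lewko's example}\label{S2}

Every compact abelian group carries its Haar probability measure $|\cdot|$. A polynomial is a finite linear combination of characters, and its spectrum is the set of characters with nonzero coefficients. A finite sequence of polynomials $f=(f_1,\dots,f_M)$ is \emph{non-overlapping} if their spectra are pairwise disjoint. For such a sequence we write
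\[
f^*=\max_{1\le m\le M}\Big|\sum_{k=1}^mf_k\Big|,\qquad \|f\|=\Big(\sum_{k=1}^M\|f_k\|_2^2\Big)^{1/2}=\Big\|\sum_{k=1}^Mf_k\Big\|_2 .
\]
Suppose that the $f_k$ are combinations of $\phi_1,\dots,\phi_N$. Listing the spectrum of $f_1$, then that of $f_2$, and so on, and putting the unused indices last, we get $\sigma\in\Sigma_N$ with
\begin{equation}\label{list}
T_{\sigma,N}(f_1+\dots+f_M)\ge f^* .
\end{equation}

Let $\Z_4=\{0,1,2,3\}$ be the ring of residues modulo $4$. For $0\le r<n$ put
\[
Y_r=\{y=(y_0,\dots,y_{n-1})\in\Z_4^n:\ y_0=\dots=y_{r-1}=0,\ y_r\text{ odd}\}.
\]
These sets are disjoint and $|Y_r|=4^{-r}/2$.

\begin{lemma}[Lewko \cite{Lew}]\label{ridge}
For $n\ge2$ there is a non-overlapping sequence $F$ on $\Z_4^n\times\Z_4^n$ with $\|F\|^2=2n$ such that, for $0\le r\le n/2$ and every $y\in Y_r$,
\begin{equation}\label{ridgeeq}
\big|\{x\in\Z_4^n:\ F^*(x,y)\ge4^{r-1}n\}\big|\ge4^{-r}/2 .
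\end{equation}
\end{lemma}

\begin{proof}
Let $\varepsilon(\zeta)=(i^\zeta-i^{3\zeta})/2i$, so that $\varepsilon$ takes the values $0,1,0,-1$ at $0,1,2,3$. For a word $a=(a_0,\dots,a_j)\in\Z_4^{j+1}$, $0\le j<n$, define
\[
\zeta_l=x_l-\sum_{s=0}^la_sy_{l-s}\quad(0\le l\le j),\qquad F_a(x,y)=\varepsilon(\zeta_j)\prod_{l<j}\one_{\{\zeta_l=0\}} .
\]
For fixed $y$ the $\zeta_l$ are independent and uniformly distributed. Hence $\|F_a\|_2^2=4^{-j}/2$, and the sum of these numbers over all words is $2n$.

Each character in the spectrum of $F_a$ has the form $i^{u_0\zeta_0+\dots+u_j\zeta_j}$ with $u_j$ odd. The coefficients of the $x_l$ in the exponent determine $j$ and $u_0,\dots,u_j$. The coefficient of $y_{j-s}$ is $-(u_ja_s+u_{j-1}a_{s-1}+\dots+u_{j-s}a_0)$. Since $u_j$ is invertible, these coefficients determine $a_0,a_1,\dots,a_j$ successively. So the $F_a$ have disjoint spectra. We order them lexicographically, each word preceding its extensions.

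Fix $y\in Y_r$ and let $x_0=\dots=x_{r-1}=0$; such $x$ form a set of measure $4^{-r}$. The triangular system
\[
x_{r+m}=\sum_{s=0}^mb_sy_{r+m-s},\qquad0\le m<n-r,
\]
has a unique solution $b$, which is uniformly distributed on $\Z_4^{n-r}$ as $x$ runs through this set. We have $\zeta_l=0$ for $l<r$ and $\zeta_{r+m}=\sum_{s\le m}(b_s-a_s)y_{r+m-s}$. Therefore $F_a(x,y)=0$ if $j<r$. If $j=r+m$, then $F_a(x,y)=0$ unless $a_s=b_s$ for all $s<m$, and in that case
\[
F_a(x,y)=\varepsilon(y_r)\,\varepsilon(b_m-a_m)
\]
whatever the $r$ letters $a_{m+1},\dots,a_j$ are. A word with a nonzero value has $a_m\ne b_m$, so it precedes $b$ exactly when $a_m<b_m$. The sum of $F_a(x,y)$ over the words preceding $b$ is thus
\[
\varepsilon(y_r)\,4^r\sum_{m<n-r}\ \sum_{e=1}^{b_m}\varepsilon(e)=\varepsilon(y_r)\,4^r\,\#\{m<n-r:\ b_m\in\{1,2\}\}.
\]
By symmetry the last cardinality is at least $(n-r)/2\ge n/4$ for at least half of all $b$. This gives \eqref{ridgeeq}.
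\end{proof}

\section{Affine systems and concentration kernels}\label{S3}

By an \emph{affine system} with parameter $z\in\F_2^\ell$ and $q$ unknowns we mean a homogeneous linear system
\[
A(z)\beta=0,\qquad\beta\in\F_2^q,
\]
in which every entry of the matrix $A(z)$ is an affine function of $z$. Its \emph{nullity} is the integer $d(z)=\dim\ker A(z)$. If several systems in disjoint sets of unknowns are joined into one, their nullities add. We need not count equations, for the following reason.

\begin{lemma}\label{rows}
Every affine system with parameter $z\in\F_2^\ell$ and $q$ unknowns can be replaced by one that has $p=q+\ell+1$ equations and the same solutions for every $z$.
\end{lemma}

\begin{proof}
Let $R$ be a uniformly random matrix over $\F_2$ with $p$ rows. If $A(z)\beta\ne0$, then $RA(z)\beta=0$ with probability $2^{-p}$. There are at most $2^{\ell+q}<2^p$ pairs $(z,\beta)$. Hence for some $R$ we have $\ker RA(z)=\ker A(z)$ for all $z$.
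\end{proof}

To an affine system with $p$ equations and $q$ unknowns we attach the kernel
\begin{equation}\label{kernel}
K(z,u,v)=2^{-(p+q)/2}\sum_{\alpha\in\F_2^p}\sum_{\beta\in\F_2^q}(-1)^{\alpha\cdot A(z)\beta+\alpha\cdot u+\beta\cdot v},\qquad u\in\F_2^p,\ v\in\F_2^q .
\end{equation}

\begin{lemma}\label{conc}
{\rm(i)} For each $z$, the function $|K(z,\cdot,\cdot)|$ equals $2^{(p-q)/2+d(z)}$ on a set of measure $2^{q-p-2d(z)}$ and vanishes elsewhere.

{\rm(ii)} Let $F=(F_k)$ be a non-overlapping sequence on a finite abelian group $G$, and let $z:G\to\F_2^\ell$ be a homomorphism. Then the functions
\[
f_k(g,u,v)=F_k(g)K(z(g),u,v)
\]
form a non-overlapping sequence on $G\times\F_2^{p+q}$, with $\|f\|=\|F\|$ and $f^*=F^*|K|$.
\end{lemma}

\begin{proof}
Summing over $\alpha$ in \eqref{kernel}, we get
\[
K(z,u,v)=2^{(p-q)/2}\sum_{\beta:\,A(z)\beta=u}(-1)^{\beta\cdot v}.
\]
The last sum has modulus $2^{d(z)}$ if $u$ lies in the range of $A(z)$ and $v$ annihilates $\ker A(z)$. Otherwise it is zero. The two conditions define sets of measure $2^{q-d(z)-p}$ and $2^{-d(z)}$. This proves (i). It also shows that $\|K(z,\cdot,\cdot)\|_2=1$, whence $\|f_k\|_2=\|F_k\|_2$.

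Since $A$ is affine, $(-1)^{\alpha\cdot A(z(g))\beta}=\pm\chi_{\alpha,\beta}(g)$ for some character $\chi_{\alpha,\beta}$ of $G$, with a sign independent of $g$. So the spectrum of $f_k$ consists of the characters
\[
\chi(g)\,\chi_{\alpha,\beta}(g)\,(-1)^{\alpha\cdot u+\beta\cdot v},
\]
where $\chi$ belongs to the spectrum of $F_k$. Such a character determines $\alpha$ and $\beta$, hence $\chi$, hence $k$. The formula for $f^*$ is obvious.
\end{proof}

In Lemma \ref{ridge} the height of $F^*$ over $Y_r$ is proportional to $2^{2r}$. To make the heights equal, we need a system for which $d(z)+2r$ is essentially constant, where $r$ is the position of the first nonzero coordinate of $z$.

\section{A basic affine system}\label{S4}

In this section $\ell$ is a power of two and $z=(z_0,\dots,z_{\ell-1})$. For $0\le r<\ell$ let
\[
Z_r=\{z\in\F_2^\ell:\ z_0=\dots=z_{r-1}=0,\ z_r=1\}.
\]
Probabilities refer to the uniform distribution on $Z_r$.

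\begin{proposition}\label{basic}
There is an absolute constant $C_0$ with the following property. For every $\ell$ there exists an affine system with at most $8\ell$ unknowns such that, for each $0\le r<\ell$,
\begin{equation}\label{basiceq}
2\ell-C_0\le d(z)+2r\le2\ell
\end{equation}
for at least half of the points $z\in Z_r$.
\end{proposition}

The point of the first lemma is that the number of unknowns does not depend on the number $t$ of summands.

\begin{lemma}\label{cliff}
Let $h\ge1$ be a power of two, and let
\[
Q(z)=\sum_{j=1}^t\ \prod_{i=0}^{h-1}L_{j,i}(z)\in\F_2,
\]
where the $L_{j,i}$ are affine functions. If $\mu$ is a positive multiple of $h^t$, then there is an affine system with $h\mu$ unknowns whose nullity is $\mu$ when $Q(z)=1$ and is $0$ when $Q(z)=0$.
\end{lemma}

\begin{proof}
Joining copies of a system, we may assume that $\mu=h^t$. Let $e_i$, with $i$ taken modulo $h$, be the standard basis of $\F_2^h$. Define $B_j(z)e_i=L_{j,i}(z)e_{i+1}$. Then $B_j(z)^h=\prod_iL_{j,i}(z)\cdot I$. On the $\mu$-dimensional space $V=(\F_2^h)^{\otimes t}$ consider
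\[
B(z)=\sum_{j=1}^tI\otimes\dots\otimes B_j(z)\otimes\dots\otimes I,
\]
where $B_j(z)$ acts on the $j$th factor. The entries of $B(z)$ are affine in $z$. The summands commute, the characteristic is two, and $h$ is a power of two. So the $h$th power of the sum is the sum of the $h$th powers:
\[
B(z)^h=Q(z)\cdot I .
\]
Take unknown vectors $\beta_0,\dots,\beta_{h-1}\in V$ and the equations
\[
\beta_i=B(z)\beta_{i-1}\quad(1\le i<h),\qquad\beta_0=B(z)\beta_{h-1}.
\]
A solution is determined by $\beta_0$, and the only condition on $\beta_0$ is $\beta_0=Q(z)\beta_0$.
\end{proof}

A \emph{block of order $k$} is a set of integers of the form $[j2^k,(j+1)2^k)$. Let $\rho_k(r)$ denote the right endpoint $(j+1)2^k$ of the block of order $k$ that contains $r$. We shall use the following evident fact about $z\in Z_r$ and the $m$ coordinates $z_{g-m},\dots,z_{g-1}$ preceding a position $g$:
\begin{equation}\label{window}
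\begin{aligned}
&\text{if }g\le r,\text{ they all vanish;}\\
&\text{if }g>r,\text{ they all vanish with probability at most }2^{-m}.
\end{aligned}
\end{equation}
Indeed, in the second case either $z_r$ is among them, or they are independent and uniformly distributed.

\begin{lemma}\label{step}
Let $k\ge5$ and $s=\lfloor k/5\rfloor$. Let $h,t\ge1$ be powers of two such that
\begin{equation}\label{ht}
t2^k\le\ell,\qquad h^t\le4^s .
\end{equation}
Then there is an affine system with at most $4\ell h/t$ unknowns such that, for each $r$, the equality
\begin{equation}\label{stepeq}
d(z)=2\big(\rho_k(r)-\rho_{k-s}(r)\big)
\end{equation}
fails on $Z_r$ with probability at most $2^{-s}+(t-1)2^{1-h}$.
\end{lemma}

\begin{proof}
Split $[0,\ell)$ into consecutive intervals of length $t2^k$, and let $\Gamma=[g,g+t2^k)$ be one of them. It consists of $t$ blocks of order $k$, starting at the points $g_j=g+j2^k$, $0\le j<t$. Put
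\[
\lambda_0(z)=1,\qquad\lambda_j(z)=\prod_{i=1}^{h-1}(1+z_{g_j-i})\quad(1\le j<t).
\]
For $1\le m<2^s$, let $z^{j,m}\in\F_2^{2s}$ be the vector of the $2s$ coordinates of $z$ preceding the position $g_j+m2^{k-s}$. All the coordinates used here have their indices in $\Gamma$, because $h\le4^s\le2^k$ and $2s\le2^{k-s}$. For $a\in\F_2^{2s}$ define
\[
Q_{m,a}(z)=\sum_{j=0}^{t-1}\lambda_j(z)\,(a\cdot z^{j,m}).
\]
This is a sum of $t$ products of $h$ affine functions, constant factors being allowed. The number $\mu=2^{k-3s+2}\ge4^s$ is a multiple of $h^t$. Take the system provided by Lemma \ref{cliff} for $Q_{m,a}$ and $\mu$, and add to it the equations
\begin{equation}\label{gate}
z_i\beta=0\qquad(0\le i<g),
\end{equation}
where $\beta$ is the vector of all its unknowns. Join the systems obtained for all $\Gamma$, $m$ and $a$. The total number of unknowns is at most
\[
\frac{\ell}{t2^k}\cdot2^s\cdot2^{2s}\cdot h\mu=\frac{4\ell h}{t}.
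\]

Let $z\in Z_r$. An interval $\Gamma$ lying to the right of $r$ contributes nothing to the nullity, since \eqref{gate} with $i=r$ forces $\beta=0$. An interval lying to the left of $r$ contributes nothing either, since all its $Q_{m,a}(z)$ vanish. For the interval containing $r$ the equations \eqref{gate} are void. So $d(z)$ is $\mu$ times the number of pairs $(m,a)$ with $Q_{m,a}(z)=1$ for this interval.

Let $r\in[g_{j_0},g_{j_0}+2^k)$. By \eqref{window}, $z^{j,m}=0$ for $j<j_0$, and $\lambda_{j_0}(z)=1$. Moreover, $\lambda_j(z)=0$ for all $j>j_0$ outside an event of probability at most $(t-1)2^{1-h}$. Outside this event we have $Q_{m,a}(z)=a\cdot z^{j_0,m}$ for all $m$ and $a$. A nonzero vector of $\F_2^{2s}$ has scalar product $1$ with exactly $2^{2s-1}$ vectors $a$. Since $\mu2^{2s-1}=2\cdot2^{k-s}$, we obtain
\[
d(z)=2\cdot2^{k-s}\,\#\{m:\ z^{j_0,m}\ne0\}.
\]
By \eqref{window} again, outside an event of probability at most $2^s\cdot2^{-2s}$ we have $z^{j_0,m}\ne0$ exactly for those $m$ for which $g_{j_0}+m2^{k-s}>r$. The number of such $m$ is $(\rho_k(r)-\rho_{k-s}(r))/2^{k-s}$, and \eqref{stepeq} follows.
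\end{proof}

\begin{proof}[Proof of Proposition \ref{basic}]
Let $k_*\ge24$ be a large absolute constant, to be chosen below. Put
\[
k_0=\log_2\ell,\qquad s_m=\lfloor k_m/5\rfloor,\qquad k_{m+1}=k_m-s_m,
\]
and let $M$ be the first index with $k_M<k_*$. (If $M=0$, the empty system will do.) For $m<M$ we have $s_m\ge k_m/6$, and so $k_{m+1}\le5k_m/6$. Consequently
\begin{equation}\label{geom}
\sum_{m<M}k_m^{-1/4}\lesssim k_*^{-1/4}.
\end{equation}

We apply Lemma \ref{step} with $k=k_m$ for each $m<M$. For $m=0$ we take $h_0=t_0=1$. For $1\le m<M$ we take for $h_m$ the power of two with
\[
s_m^{1/4}\le h_m<2s_m^{1/4},\qquad\text{and put}\quad t_m=h_m^2 .
\]
If $k_*$ is large, then $h_m^{t_m}\le4^{s_m}$ and $t_m\le2^{s_m}\le2^{s_{m-1}}$. The latter gives $t_m2^{k_m}\le2^{k_{m-1}}\le\ell$, so \eqref{ht} holds.

Join the $M$ systems. The number of unknowns is at most $4\ell+4\ell\sum_{1\le m<M}h_m^{-1}$. We have
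\[
h_m^{-1}\lesssim k_m^{-1/4}\quad(1\le m<M),\qquad 2^{-s_m}+(t_m-1)2^{1-h_m}\lesssim k_m^{-1/4}\quad(0\le m<M).
\]
By \eqref{geom} we can fix $k_*$ so that there are at most $8\ell$ unknowns and the probabilities of failure add up to at most $1/2$. When no failure occurs, the nullities telescope:
\[
d(z)=2\sum_{m<M}\big(\rho_{k_m}(r)-\rho_{k_{m+1}}(r)\big)=2\big(\ell-\rho_{k_M}(r)\big).
\]
Since $0<\rho_{k_M}(r)-r\le2^{k_*}$, we get \eqref{basiceq} with $C_0=2^{k_*+1}$.
\end{proof}

\section{The main lemma}\label{S5}

We first record two operations on non-overlapping sequences. Here $G$ is a finite abelian group.

\begin{lemma}[Lewko \cite{Lew}]\label{four}
For every non-overlapping sequence $f$ on $\Z_4\times G$ there is a non-overlapping sequence $g$ on $\F_2^3\times G$ such that $\|g\|=\|f\|$ and $g^*$ has the same distribution as $f^*$.
\end{lemma}

\begin{proof}
For $b_1,b_2,b_3\in\{0,1\}$ put $g_k(b_1,b_2,b_3,\cdot)=i^{b_3}f_k(b_1+2b_2+b_3,\cdot)$. As $b_1+2b_2+b_3$ is uniformly distributed modulo $4$, only the disjointness of the spectra needs checking. The characters $i^{jx}$ of $\Z_4$, $j=0,1,2,3$, are transformed into
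\[
i^{b_3},\qquad(-1)^{b_2+b_3}i^{b_1},\qquad(-1)^{b_1}i^{3b_3},\qquad(-1)^{b_2}i^{3b_1}.
\]
The frequencies of these functions on $\F_2^3$ have the forms $(0,0,*)$, $(*,1,1)$, $(1,0,*)$ and $(*,1,0)$, respectively. These four sets are disjoint.
\end{proof}

\begin{lemma}\label{spread}
Let $f$ be a real non-overlapping sequence on $\F_2^D$, and let the set $E=\{f^*\ge\lambda\}$ be nonempty. Then there is a real non-overlapping sequence $g$ on $\F_2^{2D+1}$ with $\|g\|=\|f\|$ and
\[
\big|\{g^*\ge\lambda|E|^{1/2}/4\}\big|\ge4/5 .
\]
\end{lemma}

\begin{proof}
Choose $J$ with $2/|E|\le2^J<4/|E|$; then $J\le D+1$. The union of $2^J$ independent random translates of $E$ has expected measure $1-(1-|E|)^{2^J}\ge1-e^{-2}>4/5$. Fix points $x_\gamma$, $\gamma\in\F_2^J$, for which $U=\bigcup_\gamma(E+x_\gamma)$ has measure at least $4/5$. The functions
\[
g_{\gamma,k}(x,x')=2^{-J/2}f_k(x+x_\gamma)(-1)^{\gamma\cdot x'},\qquad x'\in\F_2^J,
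\]
are non-overlapping, and $\|g\|=\|f\|$. Order them first by $\gamma$ and then by $k$. Each sum $\sum_{k\le m}g_{\gamma,k}$ is a difference of two initial sums of $g$. So for $x\in U$ we have $g^*\ge2^{-J/2}\lambda/2\ge\lambda|E|^{1/2}/4$. It remains to add $D+1-J$ dummy variables.
\end{proof}

\begin{lemma}\label{mainlemma}
There is an absolute constant $c_1>0$ such that for every $D\ge1$ there exists a real non-overlapping sequence $f$ on $\F_2^D$ with $\|f\|\le1$ and
\[
|\{f^*\ge c_1D\}|\ge4/5 .
\]
\end{lemma}

\begin{proof}
For $D<61$ the constant function will do. Otherwise let $\ell$ be the power of two with $61\ell\le D<122\ell$. Take the sequence $F$ of Lemma \ref{ridge} with $n=2\ell$, so that $\|F\|^2=4\ell$. Take also the system of Proposition \ref{basic}. It has $q\le8\ell$ unknowns and, by Lemma \ref{rows}, we may assume that it has $p=q+\ell+1\le10\ell$ equations. Apply Lemma \ref{conc} with the homomorphism
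\[
z(x,y)=(y_0,\dots,y_{\ell-1})\bmod2 .
\]
We obtain a non-overlapping sequence $f$ on $\Z_4^{4\ell}\times\F_2^{p+q}$ with $\|f\|^2=4\ell$ and $f^*=F^*|K|$.

For $0\le r<\ell$ let $E_r$ be the set of points $(x,y,u,v)$ such that
\[
y\in Y_r,\qquad z\text{ satisfies \eqref{basiceq}},\qquad F^*(x,y)\ge4^r\ell/2,\qquad K(z,u,v)\ne0 .
\]
When $y$ is uniformly distributed on $Y_r$, the vector $z$ is uniformly distributed on $Z_r$. So the first two conditions hold on a set of $y$ of measure at least $4^{-r}/4$. For each such $y$, by \eqref{ridgeeq}, Lemma \ref{conc}(i) and \eqref{basiceq}, the admissible $(x,u,v)$ have measure at least
\[
\tfrac12\,4^{-r}\cdot2^{q-p-2d(z)}\ge\tfrac12\,4^{r}\cdot2^{q-p-4\ell}.
\]
Hence $|E_r|\ge2^{q-p-4\ell}/8$. On $E_r$ we have
\[
f^*\ge\frac\ell2\,2^{(p-q)/2+d(z)+2r}\ge\frac\ell2\,2^{(p-q)/2+2\ell-C_0}=:\lambda ,
\]
and $\lambda$ does not depend on $r$. The $\ell$ sets $E_r$ are disjoint, so
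\begin{equation}\label{weak}
\lambda^2\,|\{f^*\ge\lambda\}|\ge2^{-2C_0-5}\ell^3\gtrsim\ell^2\|f\|^2 .
\end{equation}

Applying Lemma \ref{four} to each of the $4\ell$ factors $\Z_4$, we move to the group $\F_2^{D'}$, where $D'=12\ell+p+q\le30\ell$, and \eqref{weak} is preserved. The characters of this group are real. Therefore the sequences $\Re f$ and $\Im f$ are non-overlapping, and their norms do not exceed $\|f\|$. Since $f^*\le(\Re f)^*+(\Im f)^*$, one of them has maximal function at least $\lambda/2$ on a set of measure at least $|\{f^*\ge\lambda\}|/2$. Divide it by $\|f\|$ and apply Lemma \ref{spread}. By \eqref{weak}, the resulting sequence has maximal function $\gtrsim\ell\gtrsim D$ on a set of measure at least $4/5$. Finally, $2D'+1\le61\ell\le D$, and we add dummy variables.
\end{proof}

\section{Proof of the main theorem}\label{S6}

Passages from several variables to one are used in \cite{Kar20,Kar26}. We need a version in which the degree is only exponential in the number of variables.

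\begin{lemma}\label{transfer}
Let $f$ be a non-overlapping sequence on $\F_2^D$ with $\|f\|\le1$, and let $\lambda>0$. Then there is a non-overlapping sequence $g$ of trigonometric polynomials on $\T$, with frequencies in $[1,2^{38D}]$, such that $\|g\|\le1$ and
\[
|\{g^*\ge\lambda/2\}|\ge|\{f^*\ge\lambda\}|-4/\lambda^2 .
\]
\end{lemma}

\begin{proof}
Regard the $f_k$ as step functions on $\T^D$, identifying $0,1\in\F_2$ with the two halves of $\T$. Then the character with frequency $\xi\in\F_2^D$ becomes $R_\xi(\theta)=\prod_jR(\theta_j)^{\xi_j}$, where $R=1$ on $[0,1/2)$ and $R=-1$ on $[1/2,1)$. We have $|\widehat R(n)|=2/(\pi|n|)$ for odd $n$, and $\widehat R(n)=0$ for even $n$. So the Fourier coefficients of $R_\xi$ are supported on the vectors $\bn\equiv\xi\pmod2$, and these supports are disjoint for different $\xi$.

For $\bn\in\Z^D$ put $\Pi(\bn)=\prod_j\max(1,|n_j|)$, and let $H=\{\bn:\Pi(\bn)\le2^{6D}\}$. Then
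\[
\#H\le2^{12D}\sum_{\bn}\Pi(\bn)^{-2}=2^{12D}(1+\pi^2/3)^D\le2^{15D}.
\]
Since $\sum_n|\widehat R(n)|^2|n|^{1/2}\le2$, we also have
\[
\sum_{\bn\notin H}|\widehat{R_\xi}(\bn)|^2\le2^{-3D}\sum_{\bn}|\widehat{R_\xi}(\bn)|^2\,\Pi(\bn)^{1/2}\le4^{-D}.
\]
Let $v_k$ be the part of the Fourier series of $f_k$ with frequencies in $H$. The sequence $v$ is non-overlapping, $\|v\|\le1$, and $\|f_k-v_k\|_2\le2^{-D}\|f_k\|_2$. At most $2^D$ of the $f_k$ are nonzero, so $\sum_k\|f_k-v_k\|_2\le1$. By Chebyshev's inequality the set $E=\{v^*\ge\lambda/2\}\subset\T^D$ satisfies
\[
|E|\ge|\{f^*\ge\lambda\}|-4/\lambda^2 .
\]

Choose $\ba$ uniformly at random in $\{1,\dots,2^{30D}\}^D$. For $\bn\ne\bn'$ the probability that $\ba\cdot\bn=\ba\cdot\bn'$ is at most $2^{-30D}$, and $H$ contains fewer than $2^{30D}$ pairs. So we can fix $\ba$ for which the map $\bn\mapsto\ba\cdot\bn$ is injective on $H$. On $H$ we have $|\ba\cdot\bn|\le D2^{36D}<2^{37D}$. The mean of $|\{x\in\T:x\ba+\theta\in E\}|$ over $\theta\in\T^D$ equals $|E|$; fix $\theta$ for which this measure is at least $|E|$. The polynomials
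\[
g_k(x)=\exp(2\pi i\,2^{37D}x)\,v_k(x\ba+\theta)
\]
have frequencies in $[1,2^{38D}]$. By the injectivity they are non-overlapping and $\|g\|=\|v\|$. Since $g^*(x)=v^*(x\ba+\theta)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For bounded $N$ we can take $P=\phi_1$, so let $N$ be large. Put $D=\lfloor(\log_2N)/38\rfloor$ and take the sequence $f$ of Lemma \ref{mainlemma}.

In the Walsh case identify $\F_2^D$ with the first $D$ binary digits of $x$, and multiply each $f_k$ by $\phi_{2^D}$. The spectra then lie in $[2^D,2^{D+1})\subset[1,N]$, and $f^*$ is unchanged. In the trigonometric case apply Lemma \ref{transfer} with $\lambda=c_1D$.

In both cases we get a non-overlapping sequence of combinations of $\phi_1,\dots,\phi_N$, of norm at most $1$, whose maximal function is at least $c_1D/2$ on a set of measure at least $1/2$. Let $P$ be its sum, normalized in $L^2$. Then \eqref{list} gives \eqref{maineq}.
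\end{proof}

\section{Proof of Corollary \ref{CRC}}

The sufficiency of \eqref{RC} is contained in Theorem \ref{MR}. Suppose that \eqref{RC} fails. Since $w$ is nondecreasing, there are powers of two $N_k\ge4$ such that
\[
N_{k+1}\ge2N_k,\qquad w(2N_k)\le k^{-4}\log^2N_k .
\]
Let $P_k$ and $\sigma_k$ be given by Theorem \ref{main} for $N=N_k-1$, and let $E_k$ be the set in \eqref{maineq}. In the Walsh case, translations below are dyadic.

For independent uniformly distributed $t_k$ and fixed $x$, the events $x\in E_k+t_k$ are independent and have probability at least $1/2$. By the Borel--Cantelli lemma and Fubini's theorem we can fix the $t_k$ so that almost every $x$ lies in infinitely many of the sets $E_k+t_k$. Consider the series
\[
\sum_{k=1}^\infty\frac{k}{\log N_k}\,\phi_{N_k}(x)\,P_k(x-t_k).
\]
Its $k$th term has spectrum in $(N_k,2N_k)$. Put $\sigma(N_k+n)=N_k+\sigma_k(n)$ for $1\le n<N_k$, and let $\sigma$ fix all other integers. Write the series as $\sum a_n\phi_{\sigma(n)}$. Then
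\[
\sum_n|a_n|^2w(n)\le\sum_k\frac{k^2w(2N_k)}{\log^2N_k}\le\sum_k\frac1{k^2}<\infty .
\]
For $x\in E_k+t_k$ there is $m<2N_k$ with $\big|\sum_{N_k<n\le m}a_n\phi_{\sigma(n)}(x)\big|\gtrsim k$. Hence the partial sums are unbounded almost everywhere. \qed

\section{Proof of Corollary \ref{CUC}}

Put $\nu_k=2^{10^k}$, so that $\nu_{k+1}=\nu_k^{10}$. We have $\sum_{\nu_k<n\le\nu_{k+1}}(\log n)/n\sim100^k$. As $w$ is monotone, \eqref{UC} is equivalent to
\begin{equation}\label{UC2}
\sum_{k=1}^\infty\frac{100^k}{w(\nu_k)}<\infty .
\end{equation}

The sufficiency is classical, and we recall the argument. Fix a rearrangement. Let $M_k$ be the maximal partial sum of the terms with $\nu_k<n\le\nu_{k+1}$, taken in the induced order, and let $A_k$ be the $\ell^2$ norm of their coefficients. By Theorem \ref{MR}, \eqref{weight} and \eqref{UC2},
\[
\sum_k\|M_k\|_2\lesssim\sum_k10^kA_k\le\Big(\sum_k\frac{100^k}{w(\nu_k)}\Big)^{1/2}\Big(\sum_kw(\nu_k)A_k^2\Big)^{1/2}<\infty .
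\]
So $\sum_kM_k(x)<\infty$ almost everywhere, and at such points the rearranged series converges.

For the necessity we need a localized form of Theorem \ref{main}. Let $\D_k$ be the partition of $[0,1)$ into $\nu_k$ equal intervals. Put $\Lambda_k=c\log\nu_k$, with $c$ from \eqref{maineq}, and fix $k_0\ge1$ with $\Lambda_{k_0}\ge1$.

\begin{lemma}\label{local}
For $k\ge k_0$ there are functions $u_{\Delta,l}$ and polynomials $U_{\Delta,l}$, where $\Delta\in\D_k$ and $1\le l\le\nu_k$, a union $E_k$ of intervals of $\D_{k+1}$, and integers $m(\Delta')\in[0,\nu_k]$, $\Delta'\in\D_{k+1}$, with the following properties.

{\rm(a)} The $U_{\Delta,l}$ are non-overlapping, their spectra lie in $(\nu_k,\nu_{k+1})$, and
\[
\sum_{\Delta,l}\|U_{\Delta,l}\|_2^2\le1,\qquad\sum_{\Delta,l}\|U_{\Delta,l}-u_{\Delta,l}\|_2\lesssim\nu_k^{-1/2}.
\]

{\rm(b)} For every $\Delta\in\D_k$, the $u_{\Delta,l}$ vanish outside $\Delta$, and $|E_k\cap\Delta|\ge|\Delta|/8$.

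{\rm(c)} If $x\in\Delta'\subset\Delta$, where $\Delta'\in\D_{k+1}$ and $\Delta\in\D_k$, then
\[
\Re\sum_{l\le m(\Delta')}u_{\Delta,l}(x)\ge\frac{\Lambda_k}2\,\one_{E_k}(x).
\]
\end{lemma}

\begin{proof}
Write $\nu=\nu_k$, and let $P=\sum_lc_l\phi_{\sigma(l)}$ be given by Theorem \ref{main} for $N=\nu$. For the $j$th interval $\Delta\in\D_k$, $1\le j\le\nu$, define
\[
u_{\Delta,l}(x)=\varepsilon_\Delta c_l\,\one_\Delta(x)\,\phi_{j\nu^6+\sigma(l)\nu^4}(x)=\varepsilon_\Delta c_l\,\one_\Delta(x)\,\phi_{j\nu^6}(x)\,\phi_{\sigma(l)}(\nu^4x),
\]
where $\varepsilon_\Delta\in\{\pm1,\pm i\}$. By \eqref{maineq} and periodicity, $\max_m|\sum_{l\le m}u_{\Delta,l}|\ge\Lambda_k$ on at least half of $\Delta$. So we can choose $\varepsilon_\Delta$ (real in the Walsh case) such that
\begin{equation}\label{repart}
\max_m\,\Re\sum_{l\le m}u_{\Delta,l}\ge\Lambda_k/\sqrt2
\end{equation}
on a subset of $\Delta$ of measure at least $|\Delta|/8$.

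Let $E_k$ be the union of the intervals $\Delta'\in\D_{k+1}$ containing a point at which \eqref{repart} holds. For such $\Delta'$ let $m(\Delta')$ be a maximizing index at such a point. For the other $\Delta'$ put $m(\Delta')=0$. In the Walsh case the sums in \eqref{repart} are constant on $\Delta'$. In the trigonometric case they oscillate on $\Delta'$ by at most $4\pi\nu^7\cdot\nu^{1/2}\cdot\nu^{-10}<1/5\le\Lambda_k/5$. This gives (b) and (c).

The numbers $j\nu^6+\sigma(l)\nu^4$ are distinct multiples of $\nu^4$ in $(\nu^6,2\nu^7)$. In the Walsh case take $U_{\Delta,l}=u_{\Delta,l}$; its spectrum lies in $j\nu^6+\sigma(l)\nu^4+[0,\nu)$. In the trigonometric case obtain $U_{\Delta,l}$ from $u_{\Delta,l}$ by replacing $\one_\Delta$ with its Fourier sum over $|n|<\nu^4/2$. Then $\|U_{\Delta,l}-u_{\Delta,l}\|_2\lesssim|c_l|\nu^{-2}$. In both cases $\|U_{\Delta,l}\|_2^2\le|c_l|^2|\Delta|$. Since $\sum|c_l|^2=1$ and $\sum|c_l|\le\nu^{1/2}$, (a) follows.
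\end{proof}

Suppose now that \eqref{UC2} fails. Then the numbers $\tau_k=\Lambda_k^2/w(\nu_{k+1})$, $k\ge k_0$, have infinite sum. Put
\[
\beta_k=\frac{\tau_k}{\tau_{k_0}+\dots+\tau_k}\le1,\qquad\alpha_k=\frac{\beta_k}{\Lambda_k}\le1 .
\]
By the Abel--Dini theorem,
\[
\sum_k\beta_k=\infty,\qquad\sum_k\alpha_k^2\,w(\nu_{k+1})=\sum_k\frac{\beta_k^2}{\tau_k}<\infty .
\]
By (a), the series
\begin{equation}\label{bad}
\sum_{k\ge k_0}\alpha_k\sum_{\Delta\in\D_k}\sum_{l=1}^{\nu_k}U_{\Delta,l},
\end{equation}
expanded in the $\phi_n$, satisfies \eqref{weight}. Also by (a), the series of the differences $\alpha_k(U_{\Delta,l}-u_{\Delta,l})$ converges absolutely almost everywhere. So it suffices to order the functions $\alpha_ku_{\Delta,l}$ in such a way that their partial sums are unbounded almost everywhere. We then give the same order to the polynomials in \eqref{bad}, write the terms of each polynomial consecutively, and insert the zero terms one at a time between the polynomials.

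By (b), conditioning successively on $\D_{K},\D_{K-1},\dots$, we get
\[
\int_0^1\exp\Big(-\sum_{k=k_0}^K\beta_k\one_{E_k}\Big)\le\prod_{k=k_0}^K\Big(1-\frac{1-e^{-\beta_k}}8\Big)\longrightarrow0\qquad(K\to\infty).
\]
Hence $\sum_k\beta_k\one_{E_k}=\infty$ almost everywhere. Choose $k_0<k_1<\cdots$ so that
\begin{equation}\label{groups}
\sum_{k_s\le k<k_{s+1}}\beta_k\one_{E_k}(x)\ge s
\end{equation}
outside a set of measure $2^{-s}$. For almost every $x$, \eqref{groups} holds for all large $s$.

The terms with $k_s\le k<k_{s+1}$ form the $s$th group, and the groups follow each other in their natural order. To order the $s$th group, define a list $\mathcal L(\Delta)$ for each $\Delta\in\D_k$ by downward induction on $k$. Start with the list $\alpha_ku_{\Delta,1},\dots,\alpha_ku_{\Delta,\nu_k}$. If $k<k_{s+1}-1$, then for each $\Delta'\in\D_{k+1}$ contained in $\Delta$ insert the whole list $\mathcal L(\Delta')$ into the gap that follows the $m(\Delta')$th of these $\nu_k$ terms (before the first term if $m(\Delta')=0$). Finally, concatenate the lists $\mathcal L(\Delta)$, $\Delta\in\D_{k_s}$.

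Given $x$, let $\Delta_k$ be the interval of $\D_k$ containing it. Cut the $s$th group inside the list $\mathcal L(\Delta_{k_{s+1}-1})$, after the first $m(\Delta_{k_{s+1}})$ terms of that list. By (b), only the terms belonging to the intervals $\Delta_k$ can be nonzero at $x$. The term $\alpha_ku_{\Delta_k,l}$ precedes the cut exactly when $l\le m(\Delta_{k+1})$. By (c) and \eqref{groups}, for almost every $x$ and all large $s$, the terms of the group preceding the cut have a sum with real part
\[
\sum_{k_s\le k<k_{s+1}}\alpha_k\,\Re\sum_{l\le m(\Delta_{k+1})}u_{\Delta_k,l}(x)\ge\frac12\sum_{k_s\le k<k_{s+1}}\beta_k\one_{E_k}(x)\ge\frac s2 .
\]
So the partial sums are unbounded almost everywhere. \qed

\section{Proof of Corollary \ref{CK}}

Let $N=2^D\le n<2^{D+1}$. By Lemma \ref{mainlemma} there are an ordering $\xi_1,\dots,\xi_N$ of $\F_2^D$, real numbers $c_k$ with $\sum c_k^2\le1$, indices $m(x)$ and signs $\varepsilon(x)$ such that
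\[
\frac1N\sum_{x\in\F_2^D}\varepsilon(x)\sum_{k\le m(x)}c_k(-1)^{\xi_k\cdot x}\gtrsim D .
\]
Changing the order of summation and using the Cauchy--Schwarz inequality, we obtain
\[
\sum_{k=1}^N\Big|\sum_{x:\,m(x)\ge k}\varepsilon(x)(-1)^{\xi_k\cdot x}\Big|^2\gtrsim N^2D^2 .
\]
Enumerate $\F_2^D$ as $x_1,\dots,x_N$ so that $m(x_j)$ is nonincreasing. Then each set $\{x:m(x)\ge k\}$ is an initial segment of this enumeration, and so
\begin{equation}\label{dual}
\frac1N\sum_{\xi\in\F_2^D}\max_{m\le N}\Big|\sum_{j=1}^m\varepsilon(x_j)(-1)^{\xi\cdot x_j}\Big|^2\gtrsim ND^2 .
\end{equation}
The functions $\psi_j(\xi,\delta)=\varepsilon(x_j)^\delta(-1)^{\xi\cdot x_j}$, $1\le j\le N$, are orthonormal on $\F_2^D\times\{0,1\}$, and
\[
\psi_j(\xi,0)\,\psi_j(\xi',1)=\varepsilon(x_j)(-1)^{(\xi+\xi')\cdot x_j}.
\]
The pairs of points with $\delta=0$ and $\delta'=1$ make up a quarter of the product space. Realize the $\psi_j$ as dyadic step functions on $(0,1)$, and append $n-N$ Rademacher functions of higher order. Then \eqref{dual} gives \eqref{kash}. \qed

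\end{document}
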